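# Genus one mirror symmetry for Calabi–Yau complete intersections in toric Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the genus one mirror conjecture of Bershadsky–Cecotti–Ooguri–Vafa for the Batyrev–Borisov pairs given by complete intersections of ample divisors in smooth projective toric varieties. The dimension and the number of moduli are arbitrary. We compute both the genus one Gromov–Witten potential and the analytic torsion of the mirror in closed form. We also show that the leading asymptotics of the BCOV invariant along any algebraic degeneration are determined by a motivic volume.

## 1. Introduction

Bershadsky, Cecotti, Ooguri and Vafa [BCOV] conjectured that the genus one Gromov–Witten invariants of a Calabi–Yau manifold are computed by analytic torsion on its mirror family. Fang, Lu and Yoshikawa [FLY] made this precise by constructing the BCOV invariant $\tau$ of a threefold. It was extended to all dimensions in [EFM1]. It was extended to Calabi–Yau varieties with canonical singularities in [Zha, FZ], where it is shown to be a birational invariant.

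For strict Calabi–Yau manifolds of dimension at least three, the conjecture was known in these cases:

- the quintic threefold [FLY, Zi];
- hypersurfaces in projective space [EFM2, Zi];
- the intersection of two cubics in $\mathbb P^5$ [EP, Po].

All of them have a single modulus. On the Gromov–Witten side, Popa [Po] treated complete intersections in projective space. Kim and Lho [KL] gave a localization formula for toric complete intersections and evaluated it for projective space. To my knowledge, the cases known with several moduli are built from surfaces, tori and products; see [FLY, §13] and [AE].

### Setting

Let $P$ be a smooth projective toric variety of dimension $N$, with rays $v_\rho\in\mathbb Z^N$ and toric divisors $D_\rho$. Partition the rays into sets $\Pi_1,\dots,\Pi_r$, and assume that each $L_a=\sum_{\rho\in\Pi_a}D_\rho$ is ample. Let $X$ be a general complete intersection of $L_1,\dots,L_r$, of dimension $n=N-r\ge1$. Its genus one potential is
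$$F_1(\mathbf t)=-\frac1{24}\int_Xc_{n-1}(X)\,\mathbf t+\sum_{\beta\ne0}N_{1,\beta}\,e^{\mathbf t\cdot\beta},\qquad \mathbf t\in H^2(P,\mathbb C).$$

Put $\mathbb T=H^2(P,\mathbb C^*)$. A basis of $H^2(P,\mathbb Z)$ consisting of ample classes $p_i$ gives coordinates $q_i$. Write $\log q=\sum p_i\log q_i$ and $\mathbb D=\{0<|q_i|\ll1\}$. The mirror map $\mathbf t(q)$ is defined by
$$I(q)=e^{\log q}\sum_{\beta\text{ effective}}q^\beta\,\frac{\prod_a\prod_{j=1}^{L_a\cdot\beta}(L_a+j)}{\prod_\rho\prod_{j=1}^{D_\rho\cdot\beta}(D_\rho+j)}=I_0(q)\bigl(1+\mathbf t(q)+\cdots\bigr),$$
where $\prod_{j=1}^l$ means $\prod_{j\le l}/\prod_{j\le0}$.

Choose characters $\gamma_\rho$ of $\mathbb T$ with $\prod\gamma_\rho^{D_\rho\cdot\beta}=q^\beta$. On $T=(\mathbb C^*)^N$ put
$$f_a=1-\sum_{\rho\in\Pi_a}\gamma_\rho x^{v_\rho},\qquad Y_q^\circ=\{f_1=\dots=f_r=0\},\qquad \eta=\operatorname{Res}\frac{d\log x}{f_1\cdots f_r}.$$
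Let $\mathbb T^\circ\subset\mathbb T$ be the locus where $Y_q^\circ$ is smooth. It contains $\mathbb D$ by [GKZ, Ch. 10]. Let $\Delta$ be the discriminant, normalized so that $\Delta(0)=1$. (Set $\Delta=1$ if $\mathbb T\setminus\mathbb T^\circ$ is not a divisor.)

For $q\in\mathbb T^\circ$, the Batyrev–Borisov mirror $Y_q$ is the closure of $Y_q^\circ$ in the toric variety of the Newton polytope of $f_1\cdots f_r$. It has canonical singularities and trivial canonical sheaf [BB]. Let $\widetilde Y_q$ be its resolution induced by a fixed projective toric resolution. For $n\le3$ this can be taken crepant. We write $\chi(Y)$ for the stringy Euler number and $\|\cdot\|$ for Hodge norms.

We will see that $H^\bullet(\widetilde Y_q)$ has a Hodge–Tate limit at $q=0$. So on $\mathbb D$ the monodromy weight filtration $M$ is opposite to the Hodge filtration, and $\operatorname{Gr}_F^p\cong\operatorname{Gr}^M_{2p}\otimes\mathcal O$. A flat frame of $\det\operatorname{Gr}^M_{2p}$ gives the *canonical frame* $\tilde\eta_p$ of $\det H^{p,n-p}(\widetilde Y_q)$.

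### Results

The first theorem is the BCOV conjecture in the form proved for projective hypersurfaces in [EFM2].

**Theorem A.** *The series $F_1(\mathbf t(q))$ converges on $\mathbb D$, and there is a constant $C>0$ such that*
$$\tau(Y_q)=C\,\Bigl|e^{(-1)^nF_1(\mathbf t(q))}\Bigr|^4\;\|\tilde\eta_n\|^{\chi(Y)/6}\prod_{p=0}^n\|\tilde\eta_p\|^{-2(-1)^np}.$$

This covers all Calabi–Yau complete intersections in projective spaces and the anticanonical hypersurfaces of all toric Fano manifolds.

Theorem A follows from closed formulas for its two sides. In §2.3 we define Wronskians $\mathrm{Wr}_j$ of a hypergeometric series, and algebraic frames $e_j$ of determinants of Hodge bundles. Put
$$\varkappa_n=\frac{(n+1)(3n-2)}{48}.$$

**Theorem B.** *We have*
$$F_1(\mathbf t(q))=\frac{\chi(X)}{24}\log I_0-\frac1{24}\int_Xc_{n-1}\log q-\varkappa_n\log\Delta-\frac12\sum_{j=0}^{N-1}\log\mathrm{Wr}_j.\tag{1}$$
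*On all of $\mathbb T^\circ$, up to an additive constant,*
$$(-1)^n\log\tau(Y_q)=\frac{\chi(X)}{12}\log\|\eta\|^2-\frac1{12}\int_Xc_{n-1}\log|q|^2-2\varkappa_n\log|\Delta|^2-\sum_{j=0}^{N-1}(N-j)\log\|e_j\|^2.\tag{2}$$

The third theorem is not specific to toric geometry. Write $\operatorname{ord}g=\kappa$ if $g=\kappa\log|t|^2+O(\log\log|t|^{-1})$ as $t\to0$.

Let $(Y_t,\eta_t)$ be an algebraic one-parameter family of projective Calabi–Yau varieties with canonical singularities and volume forms, defined for small $t\neq0$. Let $\mathcal V_\ell(y)$ be the motivic integral of $|\eta|$ over the $\mathbb C((t^{1/\ell}))$-points of a resolution, realized by
$$[V]\mapsto\sum(-1)^i\dim\operatorname{Gr}_F^pH_c^i(V)\,y^p.$$
It is normalized so that a smooth model on which $\eta$ is a relative volume form contributes the class of its special fibre.

**Theorem C.** *The order $\kappa=\operatorname{ord}\bigl(\log\tau(Y_t)-\frac{\chi(Y)}{12}\log\|\eta_t\|^2\bigr)$ exists. For sufficiently divisible $\ell$,*
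$$\mathcal V_\ell(1)=\chi(Y),\qquad \mathcal V_\ell'(1)=12\kappa\ell+\mathrm{const}.$$

Other formulas for $\kappa$, for smooth $Y_t$, are in [EFM1, EF].

As in [FLY, EFM2], the constant in Theorem A is not determined. If the $L_a$ are only nef, we obtain the leading term of the conjecture (§5), but not the full statement.

The proof of (2) follows the strategy of [FLY]: a curvature equation together with boundary behaviour. The proof of (1) starts from the Kim–Lho form of Givental's genus one formula [Gi]. A trace identity (Lemma 4) separates the Wronskians from it. What remains is a rational one-form, and we compute its residues.

## 2. The mirror family

### 2.1. The Cayley cone

Put $m=N+r$. In $\mathbb Z^m=\mathbb Z^N\oplus\mathbb Z^r$, let $b_a$ be the last $r$ basis vectors, and let $b_\rho=v_\rho+b_a$ for $\rho\in\Pi_a$. The index $i$ runs over all $\rho$ and all $a$. Set
$$\gamma_a=-1,\qquad f=\sum_i\gamma_ix^{b_i}=-\sum_ax^{b_a}f_a,\qquad \mathbf b=\sum_ab_a.$$
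Let $\mathcal C$ be the cone spanned by the $b_i$. Grade $S=\mathbb C[\mathcal C\cap\mathbb Z^m]$ by $\deg x^{b_i}=1$. Let $T'$ be the open torus of $\operatorname{Proj}S$, and let $Z_f\subset T'$ be the zero set of $f$.

The fan of the total space of $\bigoplus L_a^{-1}$ is a unimodular triangulation of $\mathcal C$. So $S$ is generated in degree one, with Hilbert series
$$\sum_j\dim H^{2j}(P)\,s^j\big/(1-s)^m.$$
By the theorems of Hochster and Stanley, $S$ is Gorenstein. Put $\mu=\dim H^\bullet(P)$.

**Lemma 1.** *The $b_i$ on any proper face of $\mathcal C$ form part of a lattice basis.*

*Proof.* Otherwise the triangulation of the face has an interior wall. Its wall relation is a nonzero effective class $\beta$, in which $b_a$ has coefficient $-L_a\cdot\beta\neq0$. So the face contains every $b_a$. But $\mathbf b$ is interior to $\mathcal C$, because the fan of $P$ is complete. ∎

Every proper subsystem of $(f_a)$ comes from a proper face. So does every system of initial forms along a nonzero cocharacter. By Lemma 1, such a system defines a constant smooth family, whose fibre is a product of a torus and hyperplane complements
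$$\mathcal P_k=\{X_1+\dots+X_k=0\}\subset(\mathbb C^*)^k/\mathbb C^*.$$
It follows that $\widetilde Y_q$ is transverse to the toric boundary for every $q\in\mathbb T$, and that its boundary strata have constant cohomology of Tate type. Also, $Y_q^\circ$ is smooth, or has one node, exactly when $Z_f$ does.

The Newton polytope of a proper nonempty partial product of the $f_a$ is a product of unimodular simplices, so it has no relative interior lattice point. The Koszul complex then shows that $Y_q$ is connected.

### 2.2. The Jacobian ring

Let $\xi$ run over the invariant vector fields on $(\mathbb C^*)^m$, and put $R=S/(\xi f)=\bigoplus R_j$. Over $\mathbb T^\circ$ the $\xi f$ give a regular sequence, so $\dim R_j=\dim H^{2j}(P)$.

For $\lambda\in\mathbb C^m$ put $f_\lambda=f-\log x^\lambda$. Over $\mathbb T^\circ$ the map $(\xi f):\operatorname{Spec}S\to\mathbb C^m$ is finite and flat of degree $\mu$. Thus, for general $\lambda$, the function $f_\lambda$ has $\mu$ critical points, all nondegenerate. A homogeneous lift of a basis of $R$ restricts to a basis of functions on them.

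At a general point of $\{\Delta=0\}$, the hypersurface $Z_f$ has a single node $x_0$. Along a curve transverse to the discriminant, $\partial_tf(x_0)\neq0$ [GKZ, Ch. 1].

**Lemma 2.** *At such a point, $\dim R_j=\dim H^{2j}(P)$ for $j\le N$. For general $\lambda$, the function $f_\lambda$ has $\mu-1$ critical points, all nondegenerate. A homogeneous lift of a basis of $R_{<N}$ restricts to a basis of functions on them.*

*Proof.* The base scheme of the $\xi f$ in $\operatorname{Proj}S$ is the reduced point $x_0$. By Bertini, $S'=S/(\xi f:\xi(\lambda)=0)$ is the homogeneous coordinate ring of $\mu$ distinct points of $T'$, one of which is $x_0$. It is Gorenstein, and its Artinian reduction has socle degree $N$.

By the Cayley–Bacharach theorem [DGO], a form of degree less than $N$ that vanishes at $\mu-1$ of the points is zero in $S'$. Choose $\xi_0$ with $\xi_0(\lambda)=1$. Among the $\mu$ points, $\xi_0f$ vanishes only at $x_0$. So multiplication by it is injective on $S'_{<N}$, which gives the dimensions.

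The other $\mu-1$ points, normalized by $\xi_0f=1$, are the critical points of $f_\lambda$. Evaluation at them is injective on $S'_{N-1}$, which has dimension $\mu-1$. This gives the last claim. ∎

### 2.3. Frames

Give $z$ and $\lambda$ degree one. Consider the graded module with connection
$$\mathcal G=\mathcal O_{\mathbb T}\otimes S[z,\lambda]\Big/\sum_\xi\operatorname{im}(z\xi+\xi f_\lambda),\qquad z\nabla=z\,d+df,$$
where $d$ differentiates in $q$. A *frame* is a homogeneous basis of $\mathcal G$ over $\mathcal O[z,\lambda]$. Over $\mathbb T^\circ$, every homogeneous lift of a basis of $R$ is a frame. The flat bundle $\mathcal M=\mathcal G|_{z=1,\lambda=0}$ has a degree filtration $\mathcal M_{\le j}$ with graded pieces $R_j$.

Let $\mathsf D_i$ be the equivariant toric divisor classes of the total space of $\bigoplus L_a^{-1}$. They lift $D_\rho$ and $-L_a$, and they satisfy $\sum\mathsf D_ib_i=\lambda$. Define
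$$\mathbb I(x^v)=\prod_\rho\gamma_\rho^{\mathsf D_\rho/z}\sum_{\sum l_ib_i=-v}\ \prod_i\frac{\gamma_i^{l_i}}{\prod_{j=1}^{l_i}(\mathsf D_i+jz)}.$$
Multiplying $x^v$ by $\gamma_ix^{b_i}$ multiplies the $l$-th term by $\mathsf D_i+l_iz$. Hence $\mathbb I$ descends to a flat map on $\mathcal G$.

Choose cones $\alpha$ of $P$ such that the classes $D_\alpha=\prod_{\rho\in\alpha}D_\rho$ form a basis of $H^\bullet(P)$. Put $\phi^0_\alpha=\prod_{\rho\in\alpha}\gamma_\rho x^{b_\rho}$. Apart from the prefactor, $\mathbb I(\phi^0_\alpha)=\mathsf D_\alpha+O(q)$. These series converge at $z=1$, $\lambda=0$, so $\phi^0$ is a frame on $\mathbb D$.

Birkhoff factorization, order by order in $q$, gives a unique formal frame $\tilde\phi$ with
$$\mathbb I(\tilde\phi_\alpha)=\prod\gamma_\rho^{\mathsf D_\rho/z}\,\bigl(\mathsf D_\alpha+O(1/z)\bigr).$$
In this frame the matrix of $z\nabla$ is polynomial in $z$ and bounded as $z\to\infty$, so it is independent of $z$. Put $\tilde e_j=\bigwedge_{|\alpha|=j}\tilde\phi_\alpha\in\det R_j$.

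By Lemma 2, for $j\le N$ the sheaf $R_j$ is a vector bundle outside codimension two in $\mathbb T$. Its determinant therefore has an algebraic frame $e_j$, unique up to a monomial and a constant. The Laurent polynomial $\delta_j=\bigl(\bigwedge_{|\alpha|=j}\phi^0_\alpha\bigr)/e_j$ has no zeros on $\mathbb D$, so we can normalize $e_j$ by $\delta_j(0)=1$. Define $\mathrm{Wr}_j$ by
$$e_0\otimes\dots\otimes e_j=\mathrm{Wr}_j\cdot\tilde e_0\otimes\dots\otimes\tilde e_j.\tag{3}$$

Explicitly, let $I^{\rm loc}=\mathbb I(1)|_{z=1,\lambda=0}$. This is $I$ with numerator $\prod_a\prod_{j=0}^{L_a\cdot\beta-1}(L_a+j)$. Let $\theta_\rho$ be the derivation with $\theta_\rho q^\beta=(D_\rho\cdot\beta)q^\beta$. Then
$$\mathrm{Wr}_j=\frac1{\delta_0\cdots\delta_j}\det\Bigl(\text{coefficient of }D_{\alpha'}\text{ in }\prod_{\rho\in\alpha}\theta_\rho\,I^{\rm loc}\Bigr)_{|\alpha|,|\alpha'|\le j}.$$

### 2.4. Hodge theory

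By Batyrev and Stienstra [Ba, St], $\mathcal M$ is the Gauss–Manin system $H^{m-1}(T',Z_f)$, and $\mathcal M_{\le j}=F^{m-1-j}$. We metrize $\det R_j$ using the Hodge metrics on $\operatorname{Gr}^W\mathcal M$. A different choice of polarizations changes these metrics by constants.

We use standard facts on degenerations of geometric variations of mixed Hodge structure [PS, Ka]. In particular, for unipotent monodromy, the logarithmic norm of a frame of $\det\operatorname{Gr}_F^p$ of the Deligne extension has order zero.

**Lemma 3.**

1. *For $i\neq n$, $H^i(\widetilde Y_q)$ is constant of Tate type. The variations $H^n(\widetilde Y_q)(1-r)$ and $\operatorname{Gr}^W\mathcal M$ agree up to constant Tate summands.*
2. *The limit at $q=0$ is Hodge–Tate. Up to constant factors,*
$$\tilde\eta_n=\eta/I_0,\qquad \prod_p\|\tilde\eta_p\|^{p}=\prod_j\|\tilde e_j\|^{N-j}.$$

*Proof.* (1) Since $Y^\circ$ is affine, $H^i(\widetilde Y)$ injects into the cohomology of the boundary for $i<n$. Duality handles $i>n$.

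Let $V=\{f\neq0\}\subset T\times\mathbb P^{r-1}$. It is an affine bundle over $T\setminus Y^\circ$. Restriction, residue and boundary maps give
$$H^n(\widetilde Y)(-r)\to H^n(Y^\circ)(-r)\leftarrow H^{m-1}(V)\to H^{m-1}(T'\setminus Z_f)\to H^{m-2}(Z_f)(-1)\to\mathcal M(-1).$$
The kernels and cokernels come from tori and from the constant families of §2.1. Semisimplicity of polarizable variations gives the claim.

(2) The map $\mathbb I$ identifies the limit of $\mathcal M$ with $H^\bullet(P)$. Here $F^{m-1-j}=H^{\le2j}$, and the logarithms of monodromy are $2\pi\sqrt{-1}\,p_i$.

Since $F^m=0$, all limit weights are at most $2(m-1)$. Since $H^2(P)$ generates the cohomology ring, $H^{\ge2j}\subset M_{2(m-1-j)}$. In a mixed Hodge structure the sum of the weights is twice the sum of the Hodge indices, which forces equality. So the limit is Hodge–Tate. By homogeneity, $\mathbb I(\tilde\phi_\alpha)$ equals $D_\alpha$ plus terms of higher degree. Hence the $\tilde e_j$ are the canonical frames. By (1), $R_j$ corresponds to Hodge index $p=N-j$.

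Finally, $\eta/\tilde\eta_n$ is a single-valued period of $\eta$. The periods of $\eta$ solve the GKZ system whose solution space is spanned by the components of $I$ [St]. The single-valued solutions are the multiples of $I_0$. ∎

### 2.5. Test curves

A *test curve* is a map $\mathbb C^*\to\mathbb T$ of the form $t\mapsto q_0t^H$, where:

- $H$ is a positive integral combination of the $p_i$;
- $-H$ lies on no wall of the secondary fan of $\{b_i\}$;
- $q_0$ is general.

A test curve meets $\mathbb T\setminus\mathbb T^\circ$ only at general points of $\{\Delta=0\}$, and it does so transversally. The admissible classes $H$ span $H^2(P,\mathbb Q)$.

## 3. The Gromov–Witten potential

### 3.1. A rational one-form

Let $\phi$ be a frame, with degrees $j_\alpha$. Write $z\nabla\phi=A\phi$, where $A=A_0+zA_1+\cdots$. At a critical point $\sigma$ of $f_\lambda$ with critical value $u_\sigma$, formal stationary phase gives
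$$(-2\pi z)^{-m/2}\int\phi_\alpha\,e^{f_\lambda/z}\,d\log x\ \sim\ \Phi_{\alpha\sigma}\,e^{u_\sigma/z},\qquad\Phi=\Phi_0+z\Phi_1+\cdots.$$
The matrix $\Phi_0=\bigl(\phi_\alpha(\sigma)|_{z=0}/\sqrt{\mathrm{Hess}_\sigma}\bigr)$ is invertible. With $u=\operatorname{diag}(u_\sigma)$, we have $z\,d(\Phi e^{u/z})=A\,\Phi e^{u/z}$. In particular $A_0=\Phi_0\,du\,\Phi_0^{-1}$. Define
$$\Theta(\phi)=\operatorname{tr}(\Phi_0^{-1}\Phi_1\,du)+\operatorname{tr}(KA_1),\qquad K=\operatorname{diag}(N-j_\alpha).$$

**Lemma 4.** *Let $g\phi$ be another frame, and let $g^{(j)}$ be the diagonal block of $g$ in degree $j$. Then*
$$\Theta(g\phi)=\Theta(\phi)+\sum_j(N-j)\,d\log\det g^{(j)}.$$

*Proof.* Write $g=g_0(1+z\mathsf g+\cdots)$. The first term of $\Theta$ changes by $\operatorname{tr}(\mathsf gA_0)$. The new connection matrix $A'$ satisfies
$$g_0^{-1}A_1'g_0=A_1+[\mathsf g,A_0]+g_0^{-1}dg_0.$$
The traces $\operatorname{tr}(\mathsf gA_0)$, $\operatorname{tr}(KA_1)$ and $\operatorname{tr}(KA_1')$ are polynomial in $\lambda$ and homogeneous of degree zero. So we may evaluate them at $\lambda=0$.

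There, homogeneity gives $[K,g_0]=0$ and $[K,A_0]=A_0$. Hence $\operatorname{tr}(K[\mathsf g,A_0])=-\operatorname{tr}(\mathsf gA_0)$. The two terms involving $\mathsf g$ cancel, leaving $\operatorname{tr}(Kg_0^{-1}dg_0)$. ∎

By Lemma 4, the form
$$\Xi=\frac12\Theta(\phi)-\frac12\sum_j(N-j)\,d\log\frac{\bigwedge_{j_\alpha=j}\phi_\alpha}{e_j}-\frac1{24}\sum_\sigma d\log\frac{x^{\mathbf b}(\sigma)}{\sqrt{\mathrm{Hess}_\sigma}}\tag{4}$$
does not depend on the frame. It is symmetric in the critical points. So it is a rational one-form on $\mathbb T$, depending rationally on $\lambda$.

### 3.2. Expansion at $q=0$

Let $F^{\rm qm}(q)$ be the generating series of unpointed genus one stable quasimap invariants of $X$. The wall-crossing theorem [CK, Zho], with the divisor and dilaton equations, gives
$$F_1(\mathbf t(q))=F^{\rm qm}+\frac{\chi(X)}{24}\log I_0-\frac1{24}\int_Xc_{n-1}\log q.\tag{5}$$

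The hypotheses of [Zho] and [KL] follow from ampleness. First, $L_a$ has no $H^1$ on a genus zero quasimap or on an unpointed genus one quasimap. Second, every primitive relation has anticanonical degree at least $r$. So the unstable locus has codimension at least $r$, and the affine cone over $X$ is a complete intersection.

We recall the theorem of Kim and Lho. Let $I^{\rm eq}$ be the equivariant $I$-function, so that $\mathbb I(x^{\mathbf b})=\prod_a(-\mathsf D_a)\,I^{\rm eq}$. Let $\mathbb S(\mathsf D_\alpha)$ be the unique combination of derivatives of $I^{\rm eq}$, with coefficients in $\mathbb C(\lambda)[z][[q]]$, that equals $\mathsf D_\alpha+O(1/z)$ apart from the prefactor [KL, Prop. 2.4]. Restrict to the torus fixed points $\sigma$ and expand at $z=0$:
$$I^{\rm eq}|_\sigma=(\mathsf r_\sigma+O(z))\,e^{u_\sigma/z},\qquad\bigl(\mathbb S(\mathsf D_\alpha)|_\sigma\bigr)=\Psi(1+z\mathsf R+\cdots)\,e^{u/z}.$$
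Identify $\sigma$ with a maximal cone of the triangulation of $\mathcal C$, and put $\mathsf c_\sigma=-\sum_{i\in\sigma}(\mathsf D_i|_\sigma)^{-1}$. Then [KL, Thm. 2.6] states that
$$dF^{\rm qm}\equiv\sum_\sigma\Bigl(-\frac1{24}d\log\mathsf r_\sigma+\frac{\mathsf c_\sigma}{24}du_\sigma+\frac12\mathsf R_{\sigma\sigma}du_\sigma\Bigr).\tag{6}$$
Here $\equiv$ means equality modulo combinations of the $d\log q_i$ with coefficients in $\mathbb C(\lambda)$. In [KL] the last coefficient is written as the constant term of a two-point function. By WDVV that function is $\mathbb S(z)^t\mathbb S(z')/(z+z')$, so its constant term is $\mathsf R_{\sigma\sigma}$.

**Proposition 5.** *At $q=0$ we have $\Xi\equiv dF^{\rm qm}+\frac12\sum_{j<N}d\log\mathrm{Wr}_j$.*

*Proof.* We use Stirling's expansion
$$(-2\pi z)^{-1/2}\int X^he^{(X-\epsilon\log X)/z}\,\frac{dX}X\sim\epsilon^{h-\frac12}e^{(\epsilon-\epsilon\log\epsilon)/z}\Bigl(1-\frac{B_2(h)}{2\epsilon}z+\cdots\Bigr),\tag{7}$$
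where $B_2(h)=h^2-h+\frac16$.

Fix $\sigma$ and use the coordinates $X_i=\gamma_ix^{b_i}$ for $i\in\sigma$. Up to a term independent of the $X_i$,
$$f_\lambda=\sum_{i\in\sigma}(X_i-\mathsf D_i|_\sigma\log X_i)+O(q).$$
So each $\sigma$ gives a critical point, and these are all $\mu$ of them.

Expand the exponential of the $O(q)$ terms, and integrate term by term using $\Gamma(s+1)=s\Gamma(s)$. The result is $\mathbb I(\phi)|_\sigma$ times the product of the series (7) with $h=0$ and $\epsilon=\mathsf D_i|_\sigma$. This holds up to a factor $e^{\mathrm{const}/z}$, so the two meanings of $du_\sigma$ agree. It also follows that $\mathsf r_\sigma$ is a constant multiple of $x^{\mathbf b}(\sigma)/\sqrt{\mathrm{Hess}_\sigma}$.

By uniqueness of Birkhoff factorization, the series $\prod_a\mathsf D_a\cdot\mathbb S(\mathsf D_\alpha)$ are constant linear combinations of the $\mathbb I(\tilde\phi_{\alpha'})$. So in the frame $\tilde\phi$,
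$$(\Phi_0^{-1}\Phi_1)_{\sigma\sigma}=\mathsf R_{\sigma\sigma}+\mathsf c_\sigma/12,\qquad A_1=0.$$
Substitute this in (4), and use (3) and (6). ∎

### 3.3. Poles

Restrict $\Xi$ to a test curve. By Proposition 5, changing $\lambda$ changes $\Xi$ only by a multiple of $dt/t$. We may therefore study each point of the curve using a $\lambda$ that is general for that point. In particular, by §2.2, $\Xi$ is regular at all points of $\mathbb T^\circ$.

**Proposition 6.** *At a zero of $\Delta$, the form $\Xi$ has a simple pole with residue $-\varkappa_n$. In a frame lifting a basis of $R_{\le N}$ there, the connection on $\mathcal M$ has a simple pole. Its residue has rank one and trace $-h$, where $h=(n+1)/2$.*

*Proof.* Take such a frame $\phi$. It has one element of degree $N$. This element does not vanish at the node, because evaluation at the node is a nonzero functional on $R_N$.

The frame spans $\mathcal G$ in degrees at most $N$. So the rows of $A$ of degree less than $N$ are regular, and hence $\operatorname{tr}(KA_1)$ is regular. The middle term of (4) is also regular.

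By Lemma 2, $\mu-1$ critical points stay finite and nondegenerate. We now find the remaining one, denoted $\infty$. The Morse lemma gives a local parameter $t$, a monomial $\varrho$ of degree one, and coordinates $\zeta\in\mathbb C^{m-1}$ at the node such that
$$f_\lambda=\varrho\Bigl(t+\sum\zeta_k^2\Bigr)-\epsilon\log\varrho+\varphi(\zeta,t).$$
Here $\varphi$ is holomorphic and $\epsilon=\deg\lambda\neq0$. Substitute $\varrho=X/t$ and $\zeta=\sqrt{t/X}\,\zeta'$. Then
$$f_\lambda=\epsilon\log t+X-\epsilon\log X+\sum\zeta_k'^2+\varphi(\sqrt{t/X}\,\zeta',t).$$
For an element of $S$ of degree $j$, the amplitude becomes
$$(X/t)^{j-(m-1)/2}\,\frac{dX}X\,d\zeta'$$
times a holomorphic function of $(\sqrt{t/X}\,\zeta',t)$. At $t=0$ this function is a fixed nonzero multiple of the value of the element at the node.

The critical point $\infty$ tends to the nondegenerate point $(X,\zeta')=(\epsilon,0)$, and $du_\infty$ has residue $\epsilon$. Note that $N-(m-1)/2=h$.

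Let $\Phi'$ be $\Phi$ with the column $\infty$ multiplied by $t^h$. This does not change the diagonal of $\Phi_0^{-1}\Phi_1$. The matrix $\Phi'$ is holomorphic in $\sqrt t$. At $t=0$ its column $\infty$ has a single nonzero entry, in the row of degree $N$, and that entry is a multiple of the series in (7). By Lemma 2, $\Phi_0'$ is invertible at $t=0$.

Hence the diagonal of $\Phi_0^{-1}\Phi_1$ is regular, and its entry $\infty$ tends to $-B_2(h)/2\epsilon$. So $\frac12\Theta(\phi)$ has residue $-B_2(h)/4$.

Taking $j=r$ above shows that $x^{\mathbf b}/\sqrt{\mathrm{Hess}}$ vanishes to order $(n-1)/2$ at the critical point $\infty$. Therefore
$$\operatorname{Res}\Xi=-\frac14\Bigl(\frac{n^2-1}4+\frac16\Bigr)-\frac{n-1}{48}=-\varkappa_n.$$

Finally, let $E_\infty$ be the projection onto the last coordinate. Then
$$A=z\,d\Phi'\,\Phi'^{-1}+\Phi'\bigl(du-zhE_\infty\,dt/t\bigr)\Phi'^{-1}.$$
So $A$ has a simple pole, whose residue has one nonzero row and trace $\epsilon-zh$. Since $A$ is polynomial in $(z,\lambda)$, we may set $z=1$ and $\lambda=0$. ∎

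**Proposition 7.** *The form $\Xi$ has at most a simple pole at $t=\infty$.*

*Proof.* Put $t=s^{-\ell}$ with $\ell$ sufficiently divisible. The orders of the $\gamma_i$ in $s$ define a regular triangulation of $\mathcal C$ and a convex piecewise linear function $\psi$, integral on lattice points. The ring
$$\mathcal S=\bigoplus_v\mathbb C\{s\}\,s^{\psi(v)}x^v$$
contains $f$. Its special fibre is the deformed semigroup ring of the triangulation. That ring is Cohen–Macaulay [Bo], and the $\xi f$ give a system of parameters in it.

So $\mathcal S$ has a homogeneous basis $\phi$ over $\mathbb C\{s\}[\xi f]$. The operator $zs\nabla_{\partial_s}$ preserves $\mathcal S[z,\lambda]$. Thus $A$ has at most a simple pole in the frame $\phi$.

The critical scheme $\operatorname{Spec}\mathcal S/(\xi f_\lambda)$ is finite and flat over the $s$-disc. For general $\lambda$, its special fibre consists of the critical points of the functions $\sum_{i\in\sigma}\gamma_ix^{b_i}-\log x^\lambda$. Here $\sigma$ runs over the maximal simplices, and the torus is rescaled by $\psi|_\sigma$. These critical points are nondegenerate.

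Hence $\Phi_0^{\pm1}$ and $\Phi_1$ are regular at $s=0$, and $du$ has at most a simple pole. The other terms of (4) are multiples of logarithmic derivatives of rational functions. ∎

**Proof of (1).** On a test curve, $\Xi+\varkappa_n\,d\log\Delta$ is regular on $\mathbb C^*$ and has at most simple poles at $0$ and $\infty$. So it is a multiple of $dt/t$. By Proposition 5, the power series
$$F^{\rm qm}+\frac12\sum_{j<N}\log\mathrm{Wr}_j+\varkappa_n\log\Delta$$
vanishes on the curve. As $q_0$ is general, it vanishes identically. Now apply (5). ∎

## 4. Proof of Theorem C

The statement is compatible with base change. By semistable reduction [KM, Thm. 7.17], we may therefore assume that there is a smooth projective variety over a curve with the following properties:

- its general fibres resolve the $Y_t$;
- its special fibre $\sum Z_i$ is reduced;
- near the special fibre, $\operatorname{div}\eta=\sum a_iZ_i+\sum m_jE_j$, with $E_j$ horizontal and $m_j>0$;
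- $\sum Z_i+\sum E_j$ has simple normal crossings.

Put
$$E_J=\bigcap_{j\in J}E_j,\qquad w_J=\prod_{j\in J}\frac{-m_j}{m_j+1},\qquad\chi_{\rm st}(V)=\sum_Jw_J\,\chi(V\cap E_J).$$
Let $Z_I^\circ$ and $E_J^\circ$ be the open strata of the two divisors. We will prove
$$12\kappa=\sum_{|I|=2}\chi_{\rm st}(Z_I^\circ)-\sum_ia_i\,\chi_{\rm st}(Z_i^\circ).\tag{8}$$

This suffices. Indeed, the standard evaluation of a motivic integral on a normal crossings model (see [NS]) gives
$$\mathcal V_\ell=\sum_{I\neq\emptyset,\,J}[Z_I^\circ\cap E_J^\circ]\,(y-1)^{|I|-1}\prod_{j\in J}\frac{y-1}{y^{m_j+1}-1}\sum_{k\in\mathbb Z_{>0}^I,\ \sum k_i=\ell}y^{-\sum k_ia_i}.$$
So $\mathcal V_\ell(1)=\sum\chi_{\rm st}(Z_i^\circ)$, which equals $\chi(Y)$ by A'Campo's formula. Only $|I|\le2$ contributes to $\mathcal V_\ell'(1)$. This derivative is affine in $\ell$, and its slope is the right side of (8).

Fix a rational Kähler form on the total space. By definition [Zha, §3; FZ], up to a constant,
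$$\log\tau-\frac{\chi(Y)}{12}\log\|\eta\|^2=\sum_Jw_J\Bigl(\log T_{\rm BCOV}(E_{J,t})-\frac1{12}\int_{E_{J,t}}\log|\eta_J|^2\,c_{\rm top}\Bigr)+b(t).\tag{9}$$
Here $T_{\rm BCOV}$ is the BCOV torsion of [FLY, Def. 3.1]. The section $\eta_J$ of $K_{E_{J,t}}\otimes\bigotimes_{j\in J}\mathcal O(E_j)^{-m_j-1}$ is the leading coefficient of $\eta$ along $E_J$. The term $b(t)$ is a linear combination of integrals of Bott–Chern forms of the inclusions $TE_{J\cup j,t}\subset TE_{J,t}$.

**Step 1: two extensions of the relative tangent bundle.** Fix $J$ and put $\nu=n-|J|$. Let $\mathcal T$ be the relative tangent bundle of $E_J$, logarithmic along the special fibre.

After a toroidal blow-up of the special fibre, the same for all $J$, the kernel of $dt$ extends to a subbundle $\mathcal U\subset TE_J$. The quotient is $\mathcal Q=\mathcal O(-\mathcal R)$, where $\mathcal R$ is the zero divisor of $dt$. The fibre metrics extend smoothly to $\mathcal U$.

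Off the special fibre, $\mathcal T=\mathcal U$ and $dt$ trivializes $\mathcal Q$. We use these identifications to regard differences of characteristic classes as classes supported on the special fibre.

On $E_{J\cup j}$, both $\mathcal U_J/\mathcal U_{J\cup j}$ and $\mathcal T_J/\mathcal T_{J\cup j}$ equal $\mathcal O(E_j)$. In particular the Bott–Chern forms in (9) extend smoothly, so $b(t)$ is bounded.

**Step 2: the torsion.** Let $\mathcal K^p$ be the complex $\mathcal O\to\Omega^1\to\dots\to\Omega^p$ on $E_J$, with differential $\wedge dt$ and with $\Omega^p$ in degree zero. By [FLY, Thm. 5.4], the logarithm of the squared Quillen norm of a frame of its determinant of cohomology has order
$$\int_{\mathcal R}\sum_{i\le p}(-1)^{p-i}\operatorname{Td}(\mathcal U)\,\frac{\operatorname{Td}(\mathcal Q)-e^{-(p-i)c_1(\mathcal Q)}}{c_1(\mathcal Q)}\operatorname{ch}(\Omega^i).$$
Since $[\mathcal R]=-c_1(\mathcal Q)$, this equals
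$$\int\bigl[\operatorname{Td}(\mathcal U)\operatorname{ch}(\Lambda^p\mathcal U^*)-\operatorname{Td}(TE_J)\operatorname{ch}(\mathcal K^p)\bigr].$$

The cone of $\mathcal K^p\to\Lambda^p\mathcal T^*$ is supported on the special fibre. The induced map on determinants of cohomology vanishes to order equal to the Euler characteristic of this cone. By Riemann–Roch, the same formula therefore holds with $\Lambda^p\mathcal T^*$ in place of $\mathcal K^p$, for a frame of the determinant of cohomology of $\Lambda^p\mathcal T^*$.

By Steenbrink's theorem, that frame comes from the Deligne extension. So its logarithmic $L^2$ norm has order zero, and the formula computes the order of the analytic torsion.

For a bundle $V$ of rank $\nu$,
$$\operatorname{Td}(V)\sum_p(-1)^pp\operatorname{ch}(\Lambda^pV^*)=-c_{\nu-1}+\tfrac\nu2c_\nu-\tfrac1{12}c_1c_\nu+\cdots.$$
In $K$-theory, $TE_J=\mathcal T+\mathcal O(-\sum Z_i)+\sum_i(\mathcal O(Z_i)-\mathcal O)$. Since $Z_{i'}\cdot\sum_iZ_i=0$, this gives
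$$\operatorname{Td}(TE_J)=\operatorname{Td}(\mathcal T)\Bigl(1+\tfrac1{12}\sum_{i<i'}Z_iZ_{i'}+\cdots\Bigr).$$
The logarithmic Gauss–Bonnet formula now yields
$$12\operatorname{ord}\log T_{\rm BCOV}(E_{J,t})=\sum_{|I|=2}\chi(Z_I^\circ\cap E_J)+\int\bigl[c_1c_\nu(\mathcal T)-c_1c_\nu(\mathcal U)\bigr].\tag{10}$$

**Step 3: the correction terms.** As a section of $\det\mathcal U^*\otimes\bigotimes_{j\in J}\mathcal O(E_j)^{-m_j-1}$, the form $\eta_J$ has vertical divisor of class $\sum a_iZ_i+c_1(\mathcal T)-c_1(\mathcal U)$. By the Poincaré–Lelong formula,
$$\operatorname{ord}\int_{E_{J,t}}\log|\eta_J|^2c_\nu=\int c_\nu(\mathcal U)\Bigl(\sum a_iZ_i+c_1(\mathcal T)-c_1(\mathcal U)\Bigr).\tag{11}$$
The curvature term and the horizontal zeros do not affect the order. They contribute push-forwards of smooth top-degree forms under nonconstant holomorphic functions, and these have bounded potentials (compare [FLY, Lemma 5.8]).

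Put $\partial_J=c_\nu(\mathcal T)-c_\nu(\mathcal U)$. By adjunction,
$$c_1(\mathcal T)+\sum a_iZ_i=-\sum_{j\notin J}m_jE_j-\sum_{j\in J}(m_j+1)E_j.$$
So (10) minus (11) equals
$$\sum_{|I|=2}\chi(Z_I^\circ\cap E_J)-\sum_ia_i\chi(Z_i^\circ\cap E_J)-\int_{E_J}\partial_J\Bigl(\sum_{j\notin J}m_jE_j+\sum_{j\in J}(m_j+1)E_j\Bigr).$$

For $j\notin J$, Step 1 gives $\int_{E_J}\partial_JE_j=\int_{E_{J\cup j}}\partial_{J\cup j}E_j$. Also $m_jw_J+(m_j+1)w_{J\cup j}=0$. So the integrals cancel in the sum weighted by $w_J$. This proves (8). ∎

**The case of a node.** Suppose the total space is smooth, $\eta$ has no vertical zeros or poles, and the special fibre has one node, away from the $E_j$. Put $t=s^2$ and blow up the node. The exceptional quadric has $a_i=n-1$, and its open part has Euler number $1+(-1)^n$. The double locus is a quadric of dimension $n-1$. So (8) recovers the values found in [EFM1]:
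$$\kappa=\frac{n+1}{24}\quad(n\text{ odd}),\qquad\kappa=\frac{2-n}{24}\quad(n\text{ even}).\tag{12}$$

## 5. The large complex structure limit

In this section the $L_a$ need only be nef, provided that $Y_q$ is connected.

**Proposition 8.** *Along $q=q_0t^H$ with $H$ ample,*
$$\mathcal V_\ell(y)=(-1)^n\sum_p(-y)^p\,\chi\bigl(X,\Omega_X^p(\ell H)\bigr).$$
*Consequently $\chi(Y)=(-1)^n\chi(X)$ and $(-1)^n\kappa=-\frac1{12}\int_Xc_{n-1}H$.*

*Proof.* Replacing $H$ by $\ell H$, we may take $\ell=1$. Write $H=\sum h_\rho D_\rho$, where $h_\rho$ is the order of $\gamma_\rho$ in $t$. Proper subvarieties have measure zero, so we integrate over $Y^\circ$. We sort its points by their valuation $u\in\mathbb Z^N$, as in [NPS].

At valuation $u$, the terms of $f_a$ have orders $0$ and $h_\rho+\langle u,v_\rho\rangle$ for $\rho\in\Pi_a$. Let $\nu_a$ be the least of these orders, and let $k_a$ be the number of terms attaining it.

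Since $H$ is ample, the minimal terms belong to a cone of the unimodular triangulation of $\mathcal C$. So the initial degeneration is smooth, and it is the product of a torus and the $\mathcal P_{k_a}$. On the corresponding model $\eta$ has order $-\sum\nu_a$. As $[\mathcal P_k]=((y-1)^{k-1}+(-1)^k)/y$, we obtain in $\mathbb Z((y^{-1}))$
$$\mathcal V_1=(y-1)^N\sum_u\prod_ay^{\nu_a-1}\bigl(1-(1-y)^{1-k_a}\bigr).\tag{13}$$

On the other side, the conormal and Koszul sequences give
$$\sum_p(-y)^p\chi(\Omega_X^p(H))=\sum_p(-y)^p\chi\Bigl(P,\ \Omega^p_P(H)\prod_a\frac{1-L_a^{-1}}{1-yL_a^{-1}}\Bigr).$$
Expand each factor as $\sum_{l\ge0}y^{-l-1}(L_a^l-L_a^{l+1})$.

For an ample divisor $H'$, Bott vanishing and Danilov's description of sections [Da] show that $\sum_p(-y)^p\chi(\Omega_P^p(H'))$ is a sum over the lattice points $u$ of the polytope of $H'$. The point $u$ contributes $(1-y)^{N-k}$, where $k$ is the number of facets through $u$.

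Apply this to $H'=H+\sum l_aL_a$. The expression above becomes
$$(1-y)^N\sum_u\prod_a\sum_{l\ge0}y^{-l-1}\bigl(g_a(l)-g_a(l+1)\bigr).$$
To define $g_a$, let $-l_0$ be the minimum of $h_\rho+\langle u,v_\rho\rangle$ over $\Pi_a$, attained $k'$ times. Then $g_a(l)$ equals $0$, $(1-y)^{-k'}$ or $1$ according as $l<l_0$, $l=l_0$ or $l>l_0$.

The pair $(\nu_a,k_a)$ equals $(0,1)$, $(0,k'+1)$ or $(-l_0,k')$ according as $l_0<0$, $l_0=0$ or $l_0>0$. In each case the sum over $l$ is
$$-y^{\nu_a-1}\bigl(1-(1-y)^{1-k_a}\bigr).$$
Comparison with (13) proves the first formula.

By Riemann–Roch, $\sum(-1)^p\chi(\Omega^p_X(\ell H))=\chi(X)$ and
$$\sum(-1)^pp\,\chi(\Omega_X^p(\ell H))=\frac n2\chi(X)-\ell\int_Xc_{n-1}H.$$
Now apply Theorem C. ∎

## 6. Proof of (2) and of Theorem A

**Lemma 9.** *At a zero of $\Delta$ on a test curve,*
$$\operatorname{ord}\sum_j(N-j)\log\|e_j\|^2=\begin{cases}-(n^2-1)/8&n\text{ odd},\\-n^2/8&n\text{ even}.\end{cases}$$

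*Proof.* Work on the double cover of the disc, and measure lengths in units of $t$. Let $\mathcal L\subset\mathcal M$ be the lattice spanned by the frame of Proposition 6. By the normal form of a logarithmic connection, $\mathcal L$ has a basis with
$$t\nabla_tv_1=-hv_1,\qquad t\nabla_tv_i\in\mathbb C\,t^hv_1\quad(i>1).$$
The Deligne lattice $\mathcal L_0$ is spanned by $t^hv_1,v_2,\dots,v_\mu$. So $\mathcal L/\mathcal L_0$ is cyclic of length $h$.

Let $o(v)\ge0$ be the pole order of $v$ relative to $\mathcal L_0$. The residue on $\mathcal L_0$ is nilpotent. Hence $o(\nabla_tv)\le o(v)+1$, with equality when $o(v)>0$. Let $o_j$ be the maximum of $o$ on $\mathcal L_{\le j}=\mathcal L\cap\mathcal M_{\le j}$.

For $j<N$ we have $\nabla_t\mathcal L_{\le j}\subset\mathcal L_{\le j+1}$. This gives $o_j\le\max(0,h-N+j)$.

For the reverse inequality, the leading term of $\nabla_t^N1$ is $(\partial_tf)^N$, which does not vanish at the node. So $\nabla_t^N1$ generates $\mathcal L/\mathcal L_{\le N-1}$, and it must have pole order $h$. Thus $o(\nabla_t^j1)\ge h-N+j$. We conclude that $o_j=\max(0,h-N+j)$.

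Since $\mathcal L/\mathcal L_0$ is cyclic, $\mathcal L_0\cap\mathcal M_{\le j}$ has colength $o_j$ in $\mathcal L_{\le j}$. Hence $\operatorname{ord}\log\|e_0\otimes\dots\otimes e_j\|^2=-o_j$. Summing over $j<N$ gives the result. ∎

**Proof of (2).** Let $G$ be the left side of (2) minus the right side. The curvature formula [Zha, Thm. 0.4] extends [FLY, Thm. 4.9]. It says that
$$\log\tau-\frac{\chi(Y)}{12}\log\|\eta\|^2+\sum_Jw_J\log\|s_J\|^2$$
is pluriharmonic, where $s_J$ is a local holomorphic frame of $\bigotimes_{p,p'}\det H^{p,p'}(E_{J,q})^{(-1)^{p+p'}p}$. For $J\ne\emptyset$ the Hodge structures are constant by §2.1. By Lemma 3(1) and Proposition 8, $G$ is therefore pluriharmonic on $\mathbb T^\circ$.

Restrict $G$ to a test curve. There are three kinds of punctures.

- At $t=0$, the $e_j$ are frames of the Deligne extension. So $\operatorname{ord}G=0$ by Proposition 8.
- At a zero of $\Delta$, use (12) and Lemma 9. For $n$ odd and $n$ even respectively, $\operatorname{ord}G$ equals
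$$-\frac{n+1}{24}-\frac{n^2-1}8+2\varkappa_n\qquad\text{or}\qquad\frac{2-n}{24}-\frac{n^2}8+2\varkappa_n.$$
Both numbers are zero.
- At $t=\infty$, we have $G=O(\log|t|)$, by Theorem C and the regularity of the Gauss–Manin connection.

So $G$ extends to a harmonic function on $\mathbb C$ of logarithmic growth, and it is constant on the curve. Since $q_0$ is general and the directions $H$ span $H^2(P,\mathbb Q)$, the function $G$ is constant on $\mathbb T^\circ$. ∎

**Proof of Theorem A.** Convergence follows from (1). Subtract four times the real part of (1) from (2), and use (3). Up to a constant,
$$(-1)^n\log\tau-4\operatorname{Re}F_1=\frac{\chi(X)}{12}\log\|\eta/I_0\|^2-\sum_j(N-j)\log\|\tilde e_j\|^2.$$
By Lemma 3(2) and the equality $\chi(Y)=(-1)^n\chi(X)$, this is the assertion. ∎

**Two checks.** For $P=\mathbb P^N$, formula (1) is the Zinger–Popa formula as stated in [KL, Thm. 1.3].

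For the bicubic in $\mathbb P^2\times\mathbb P^2$, set $q_2=0$ and work to first order in $q_1$. Then
$$I_0=1+6q_1,\qquad\Delta=1-81q_1,\qquad(\mathrm{Wr}_1,\mathrm{Wr}_2,\mathrm{Wr}_3)=(1+6q_1,\ 1+33q_1,\ 1+87q_1).$$
Also $\chi(X)=-162$ and $\int_Xc_2\,(\mathbf t-\log q)=1728q_1$. Formula (1) gives $N_{1,(1,0)}=189/12$, which is the contribution of the 189 lines of that class.
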